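\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Divided Differences, Square Functions and the Sharp Rate in Preiss's Differentiability Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a real Banach space and $f:X\to\R$. For $x\in X$ and $t>0$, we measure the second divided differences of $f$, and its distance from affine functions, by
\begin{align*}
\omega(f)(x,t)&=\sup_{\|h\|\le t}\frac{|f(x+h)+f(x-h)-2f(x)|}{2t},\\
\beta(f)(x,t)&=\inf_{\xi\in X^*}\,\sup_{\|h\|\le t}\frac{|f(x+h)-f(x)-\xi(h)|}{t}.
\end{align*}
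Then $\omega(f)\le\beta(f)\le\Lip(f)$, and both quantities tend to zero with $t$ at points of Fr\'echet differentiability. In Euclidean spaces, the theory of Marcinkiewicz, Zygmund and Stein shows that at almost every point of differentiability the second divided differences are square integrable over the scales. See \cite{SZ} or \cite[Chapter VIII]{St}. Nicolau \cite{N}, treating divided differences along lines as martingales, proved a conical version of this result and a Law of the Iterated Logarithm where the square function is infinite. For a Lipschitz function on the line, the estimates of Dorronsoro \cite{D} and Jones \cite{J} give
\begin{equation}\label{jones}
\int_0^1\beta^2(f)(x,t)\,\frac{dt}{t}<\infty\quad\text{for almost every }x\in\R .
\end{equation}

In several variables these square functions involve a mean over the increments $h$. Fr\'echet differentiability concerns the supremum, and in high dimensions the two are far apart. The Carleson measure estimate behind \eqref{jones} fails for the supremum, by an example of Fang and Jones (see \cite{DS}). Passing from means to suprema leads to exponents which grow with the dimension, as in the work of Hyt\"onen and Naor \cite{HN}. In infinite dimensional Hilbert space, a Lipschitz function may be Fr\'echet differentiable only on a Gaussian null set \cite{PT}.

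Two basic results survive in infinite dimensions. Preiss \cite{P} proved that a real Lipschitz function on a space with separable dual has a dense set of points of Fr\'echet differentiability, and that these points suffice for the mean value estimate. See also \cite{LP} and \cite{LPT}. This gives no rate for $\beta(f)(x,t)\to0$. Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS} proved that $X$ is superreflexive if and only if, for each $\eps>0$, every $1$-Lipschitz function on its unit ball is $\eps$-close to affine on some ball whose radius is bounded below in terms of $\eps$. This is quantitative, but concerns one scale and a center depending on $\eps$. The purpose of this paper is to find the rate in Preiss's theorem, that is, the substitute for \eqref{jones} which is independent of the dimension.

Let $1<p\le2$. The space $X$ is \emph{$p$-smooth} with constant $K$ if
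\begin{equation}\label{smooth}
\|v+h\|^p+\|v-h\|^p\le2\|v\|^p+K\|h\|^p,\qquad v,h\in X.
\end{equation}
Hilbert spaces satisfy this with $p=K=2$. By Pisier's theorem \cite{Pi1}, every superreflexive space is $p$-smooth for some $p$ in an equivalent norm. We count scales with the measure $d\mu=dt/t$.

\begin{theor}\label{t1}
Let $X$ be $p$-smooth with constant $K$, let $q=p/(p-1)$ and $0<\delta<1$. Let $f:X\to\R$ be $1$-Lipschitz, let $a,b\in X$ and $R=\|b-a\|>0$. Then there is a point $x$, at distance at most $\delta R$ from the segment $[a,b]$, with the following properties.

(a) $f$ is Fr\'echet differentiable at $x$ and $f'(x)(b-a)\ge f(b)-f(a)-\delta R$.

(b) With a constant $C$ depending only on $p$, $K$ and $\delta$,
$$
\mu\{0<t<R:\beta(f)(x,t)>\eps\}\le C\eps^{-q}\quad\text{for every }\eps>0.
$$
If $X=\R$, the same statement holds with $q=1$.
\end{theor}

Thus a Lipschitz function on Hilbert space has a dense set of points of differentiability at which, for all $\eps$ simultaneously, it is $\eps$-close to affine at all but $O(\eps^{-2})$ of the scales $2^{-k}$, $k\ge0$. To our knowledge this is new already in $\R^d$. The proof does not use Preiss's theorem, so it also gives a short proof of that result in superreflexive spaces. By \cite{BJLPS}, no uniform rate is possible outside this class.

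In view of \eqref{jones}, one might expect the weak type estimate to improve to square integrability. It does not. Call $\phi:[0,\infty)\to[0,\infty)$ a \emph{gauge} if it is continuous, nondecreasing and vanishes exactly at $0$.

\begin{theor}\label{t2}
Let $H$ be a Hilbert space, $4\le\dim H\le\infty$, and let $\phi$ be a gauge. The following are equivalent.

(a) $\int_0^1\phi(s)s^{-3}\,ds<\infty$.

(b) Every Lipschitz function $f:H\to\R$ has a dense set of points $x$ of Fr\'echet differentiability at which $\int_0^1\phi(\beta(f)(x,t))\,dt/t<\infty$.

(c) For every $f:H\to\R$ with bounded and uniformly continuous gradient, there is a point $x$ at which $\int_0^1\phi(\omega(f)(x,t))\,dt/t<\infty$.

\noindent If $\dim H=1$, the equivalence holds with $s^{-2}$ in place of $s^{-3}$. In dimensions $2$ and $3$, (a) implies (b), and (c) implies $\phi(s)=O(s^2)$ as $s\to0$.
\end{theor}

In particular, there is a Lipschitz $C^1$ function on $\R^4$ for which the integral in \eqref{jones} diverges at \emph{every} point. The one dimensional case should be compared with Bourgain's theorem \cite{B1}, \cite{B2} that a bounded real harmonic function in the half plane has finite variation along some vertical segment ending at the boundary. Applied to the Poisson integral of $f'$, it gives a point where smooth means of the second divided differences of $f$ are integrable to the first power. For the supremum, Theorems \ref{t1} and \ref{t2} say that weak $L^1$ holds and $L^1$ fails.

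Our last result shows that the exponent in Theorem \ref{t1} is dictated by the geometry of the space.

\begin{theor}\label{t3}
Let $X$ be a Banach space and $2\le r<\infty$. Assume that there is a constant $C$ such that every $1$-Lipschitz $f:X\to\R$ satisfies
\begin{equation}\label{strong}
\inf_{x\in X}\int_0^1\beta^r(f)(x,t)\,\frac{dt}{t}\le C.
\end{equation}
Then $X$ is $r/(r-1)$-smooth in an equivalent norm.
\end{theor}

Theorem \ref{t1} gives \eqref{strong} for every $r>q$. Hence the infimum of the exponents $r\ge2$ for which \eqref{strong} holds is conjugate to the supremum of the $p$ for which $X$ has an equivalent $p$-smooth norm.

The point in Theorem \ref{t1} is the limit of a random sequence of segments. Two moves alternate. The first bends the segment through a point where $f$ is far from affine, and keeps the steeper piece. That a failure of flatness produces a larger slope is the geometric idea of \cite{P} and \cite{BJLPS}. The second move passes to a random Whitney piece of the segment, and preserves the mean of the divided difference. The penalized divided differences then form a submartingale, bounded above, whose increments control the errors to the first power. Obtaining a first power from a one-sided bound is Bourgain's idea. The Whitney pieces overlap, which allows us to control $f$ on all sides of the limit point. Convergence of the approximate derivatives is forced by a series of small penalties, in the spirit of \cite{BP} and \cite{P}.

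Section 2 contains the construction and the martingale estimates. Theorems \ref{t1}, \ref{t2} and \ref{t3} are proved in Sections 3, 4 and 5 respectively. Section 6 lists some questions. All balls are closed.

\section{The Discrete Setting}

In this section and the next one, $X$ and $f$ are as in Theorem \ref{t1}. Replacing $f$ by $R^{-1}f(R\,\cdot)$, we assume that $e=b-a$ is a unit vector. We fix a parameter $\Lambda\ge1$, to be chosen in terms of $p$ and $\delta$.

The function $\theta(v)=\|v\|^p$ is convex, so \eqref{smooth} shows that it is Fr\'echet differentiable, with $0\le\theta(v+h)-\theta(v)-\theta'(v)h\le K\|h\|^p$. As for any Fr\'echet differentiable convex function, $\theta'$ is norm continuous. Also $\|\theta'(v)\|=p\|v\|^{p-1}$. Given a bounded sequence $c=(c_n)_{n\ge1}$ in $X$, whose terms we call \emph{anchors}, put
$$
\Theta_c(v)=\Lambda\|v-e\|^p+\sum_{n\ge1}2^{-n}\|v-c_n\|^p.
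$$
With $A=K(\Lambda+1)\ge\Lambda$, we have
\begin{equation}\label{taylor}
\Theta_c(v+h)\le\Theta_c(v)+\Theta_c'(v)h+A\|h\|^p.
\end{equation}

A \emph{segment} $S=(y,v,t)$ is the path $s\mapsto y+sv$, $0\le s\le t$, with velocity $v\in X$ and duration $t>0$. We also write $S$ for its range. Its divided difference and its penalized divided difference are
$$
\Delta(S)=\frac{f(y+tv)-f(y)}{t},\qquad\Psi(S,c)=\Delta(S)-\Theta_c(v).
$$
Since $\Delta(S)\le1+\|v-e\|$ and
\begin{equation}\label{young}
u-\Lambda u^p\le\Lambda^{1-q},\qquad u\ge0,
\end{equation}
we always have $\Psi(S,c)\le2$. The functional $\xi=\Theta_c'(v)$ will serve as an approximate derivative of $f$. Its error is measured by
\begin{align*}
D(s,z)&=f(y+sv+z)-f(y)-s\Delta(S)-\xi(z),\\
G(S,c)&=\sup\left\{\frac{|D(s,z)|}{t}-9A\frac{\|z\|^p}{t^p}:\ \frac t8\le s\le\frac{7t}8,\ z\in X\right\}.
\end{align*}
Taking $z=0$ gives $G(S,c)\ge0$. It is finite because $f$ is Lipschitz and $p>1$.

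\begin{lemma}\label{bend}
Given $S=(y,v,t)$ and $c$, there are a vector $z$ and a segment $S^*$ of duration $t^*\in[t/8,7t/8]$ such that every point of $S^*$ is within $\|z\|$ of $S$, and
$$
\Psi(S^*,c)\ge\Psi(S,c)+\frac12G(S,c)+A\frac{\|z\|^p}{t^p}.
$$
\end{lemma}

\begin{proof}
Choose $(s,z)$ for which the expression defining $G=G(S,c)$ is at least $G/2$; if $G=0$, take $z=0$. If $D(s,z)\ge0$, let $t^*=s$, $h=z/t^*$ and $S^*=(y,v+h,t^*)$. Otherwise let $t^*=t-s$, $h=-z/t^*$ and $S^*=(y+sv+z,v+h,t^*)$. In both cases $S^*$ joins $y+sv+z$ with an endpoint of $S$, and
$$
\Delta(S^*)=\Delta(S)+\xi(h)+|D(s,z)|/t^*.
$$
By \eqref{taylor} and $t^*\ge t/8$,
$$
\Psi(S^*,c)-\Psi(S,c)\ge\frac1{t^*}\left(|D(s,z)|-8A\frac{\|z\|^p}{t^{p-1}}\right)
\ge\frac{t}{t^*}\left(\frac G2+A\frac{\|z\|^p}{t^p}\right).\qedhere
$$
\end{proof}

The points $2^{-n}$ and $1-2^{-n}$, $n\ge1$, divide $(0,1)$ into closed intervals $J_j$, $j\in\mathbb Z$, which we number from left to right. Put
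$$
W_j=J_{j-1}\cup J_j\cup J_{j+1},\qquad\pi_j=|W_j|/3,
$$
so that $\sum\pi_j=1$. The lengths of consecutive intervals $J_j$ differ by a factor of at most $2$. Therefore the same is true of the $W_j$, and $J_j$ is at distance at least $|W_j|/7$ from both endpoints of $W_j$. Moreover
\begin{equation}\label{small}
\sum_{|W_j|\le u}\pi_j\le\sum_{|J_i|\le u}|J_i|\le4u,\qquad u>0.
\end{equation}
For a segment $T$ of duration $t$, let $T[j]$ be its part corresponding to the times in $tW_j$. It has the same velocity as $T$, and duration $t|W_j|$. Each $J_i$ lies in three of the $W_j$, so telescoping gives
\begin{equation}\label{mart}
\sum_j\pi_j\Psi(T[j],c)=\Psi(T,c).
\end{equation}

We now define the random segments. Let $j_0,j_1,\dots$ be independent random integers with distribution $(\pi_j)$, and let $\mathcal F_k$ be generated by $j_0,\dots,j_k$. Start with $T_0=(a,e,1)$ and $c^0=(e,e,\dots)$. Given $T_k$ and $c^k$, put
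$$
S_k=T_k[j_k]=(y_k,v_k,t_k),\qquad\xi_k=\Theta_{c^k}'(v_k).
$$
Apply Lemma \ref{bend} to $(S_k,c^k)$. Call the resulting vector $z_k$ and the resulting segment $T_{k+1}$; its velocity is $v_{k+1}$. Finally, move the anchors which have been left behind:
$$
c_n^{k+1}=\begin{cases}v_{k+1}&\text{if }\|v_{k+1}-c_n^k\|>2^{-n},\\ c_n^k&\text{otherwise.}\end{cases}
$$
We fix one choice in Lemma \ref{bend} for each of the countably many values of $(j_0,\dots,j_k)$. Then $S_k$, $z_k$, $T_{k+1}$ and $c^{k+1}$ are $\mathcal F_k$-measurable. By Lemma \ref{bend} and \eqref{small},
\begin{equation}\label{ratio}
t_{k+1}\le\tfrac78t_k,\qquad\PP(t_k/t_{k+1}>u\mid\mathcal F_k)\le32/u,\quad u>0.
\end{equation}
The quantities to be estimated are
$$
\alpha_k=\frac{\|z_k\|^p}{t_k^p}+\sum_{|j-j_k|\le1}G(T_k[j],c^k),\qquad
\rho_k=\frac1{t_k}\sum_{i\ge k}\|z_i\|.
$$
Note that $\alpha_k$ is $\mathcal F_k$-measurable.

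\begin{lemma}\label{sums}
(a) $\E\Psi(S_k,c^k)\ge f(b)-f(a)$ for every $k$.

(b) $\E\sum\alpha_k\le33$ and $\E\sum\rho_k^p\le192/\Lambda$.

(c) Almost surely, the sequences $v_k$ and $\xi_k$ converge in norm.
\end{lemma}

\begin{proof}
Write $G_k=G(S_k,c^k)$ and $\sigma_k=\|z_k\|/t_k$. Moving the $n$th anchor lowers the penalty at $v_{k+1}$ by at least $2^{-n-np}\ge8^{-n}$. Hence
$$
\Psi(T_{k+1},c^{k+1})\ge\Psi(S_k,c^k)+\tfrac12G_k+A\sigma_k^p+\sum_{n:\,c_n^{k+1}\ne c_n^k}8^{-n}.
$$
By \eqref{mart}, $\E\Psi(S_k,c^k)=\E\Psi(T_k,c^k)$. These expectations exist because $\Psi\le2$, and the first is $f(b)-f(a)\ge-1$. This gives (a) and
\begin{equation}\label{budget}
\E\sum_k\left(\tfrac12G_k+A\sigma_k^p\right)+\sum_n8^{-n}\,\E N_n\le3,
\end{equation}
where $N_n$ is the total number of moves of the $n$th anchor.

Since $\pi_j\le2\pi_{j\pm1}$ and $j_k$ is independent of $(T_k,c^k)$, we have $\E G(T_k[j_k\pm1],c^k)\le2\E G_k$. Also $\rho_k\le\sum_{i\ge k}(7/8)^{i-k}\sigma_i$, so $\sum\rho_k^p\le8^p\sum\sigma_k^p$. Thus (b) follows from \eqref{budget}.

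By \eqref{budget}, almost surely each anchor moves finitely many times. Since $\|v_k-c_n^k\|\le2^{-n}$ for all $k$ and $n$, the sequence $v_k$ is then Cauchy. By dominated convergence,
$\xi_k=\Lambda\theta'(v_k-e)+\sum_n2^{-n}\theta'(v_k-c_n^k)$
converges too.
\end{proof}

Consecutive durations may be very different, and we need an estimate at the scales between them. Define
$$
\mathcal E(t)=\frac{\alpha_kt_k+\rho_{k+1}^pt_{k+1}}{t},\qquad t_{k+1}<t\le t_k.
$$

\begin{lemma}\label{weak}
The random variable
$$
Z=\ln\frac1{t_0}+\sup_{0<\lambda\le1}\lambda\,\mu\{0<t\le t_0:\mathcal E(t)>2\lambda\}
$$
has expectation bounded by an absolute constant.
\end{lemma}

\begin{proof}
The first term is controlled by \eqref{small}. Put $Y_k(\lambda)=\ln^+\big(\alpha_kt_k/(\lambda t_{k+1})\big)$. Treating the two terms of $\mathcal E$ separately and using $\ln^+u\le u$, we get
$$
\mu\{\mathcal E>2\lambda\}\le\sum_kY_k(\lambda)+\frac1\lambda\sum_k\rho_k^p.
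$$
By \eqref{ratio}, $\PP(Y_k(\lambda)>u\mid\mathcal F_k)\le32\alpha_k\exp(-u)/\lambda$ for $u\ge0$. Therefore
$$
\E(Y_k(\lambda)\mid\mathcal F_k)\le32\alpha_k/\lambda,\qquad
\E(Y_k(\lambda)^2\mid\mathcal F_k)\le64\alpha_k/\lambda.
$$
The terms of $M(\lambda)=\sum_k\big(Y_k(\lambda)-\E(Y_k(\lambda)\mid\mathcal F_k)\big)$ are martingale differences. Orthogonality and Lemma \ref{sums} give $\E M(\lambda)^2\le64\cdot33/\lambda$. Restricting $\lambda$ to the values $2^{-n}$ loses at most a factor $2$, so the supremum in the statement is at most
$$
64\sum_k\alpha_k+2\sum_k\rho_k^p+2\sum_{n\ge0}2^{-n}|M(2^{-n})|.
$$
The $n$th term of the last sum has expectation $O(2^{-n/2})$, and the lemma follows.
\end{proof}

\section{Pointwise Differentiability}

\begin{proof}[Proof of Theorem \ref{t1}]
Almost surely $Z$, $\sum\alpha_k$ and $\sum\rho_k^p$ are finite, $v_k\to v_\infty$ and $\xi_k\to\xi_\infty$. We work on this event. For $i\ge k$, every point of $S_i$ is within $\rho_kt_k$ of $S_k$, and the diameter of $S_k$ is $t_k\|v_k\|\to0$. Hence the segments converge to a point $x$, and
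\begin{equation}\label{near}
\dist(x,S_k)\le\rho_kt_k.
\end{equation}

Fix $k$ and a point $w\in S_k$ nearest to $x$. It belongs to the part of $T_k$ corresponding to some $J_j$ with $|j-j_k|\le1$. Write $S_k'=T_k[j]=(y',v_k,t')$. Then
\begin{equation}\label{central}
\frac{t_k}2\le t'\le2t_k,\qquad G(S_k',c^k)\le\alpha_k,\qquad w=y'+sv_k\ \text{ with }\ \frac{t'}7\le s\le\frac{6t'}7.
\end{equation}
Use the definition of $G(S_k',c^k)$ at this $s$, with $z=x-w+h$ and with $z=x-w$, and subtract. We obtain, for every $h\in X$,
$$
|f(x+h)-f(x)-\xi_k(h)|\le4\alpha_kt_k+54A\rho_k^pt_k+36A\frac{\|h\|^p}{t_k^{p-1}}.
$$
Since $\rho_kt_k=\|z_k\|+\rho_{k+1}t_{k+1}$, we have $\rho_k^pt_k\le2\alpha_kt_k+2\rho_{k+1}^pt_{k+1}$. Thus, with $C_0=112A$,
\begin{equation}\label{flat}
|f(x+h)-f(x)-\xi_k(h)|\le C_0\left(t\,\mathcal E(t)+\frac{\|h\|^p}{t^{p-1}}\right),\qquad t_{k+1}<t\le t_k.
\end{equation}

Fix $0<\eps\le1$. Call a radius $r$ \emph{good} if $t=r\eps^{1-q}$ satisfies $t\le t_0$ and $\mathcal E(t)\le2\eps^q$. For such $r$, and the $k$ determined by $t$, \eqref{flat} gives
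\begin{equation}\label{good}
|f(x+h)-f(x)-\xi_k(h)|\le3C_0\eps r,\qquad\|h\|\le r.
\end{equation}
As $\mu$ is invariant under dilations, the radii in $(0,1)$ which are not good have measure at most
$$
\mu\{\mathcal E>2\eps^q\}+\ln\frac1{t_0}+(q-1)\ln\frac1\eps\le(Z+1)\eps^{-q}.
$$
Since $\beta(f)\le1$, this proves the estimate in (b) with the random constant $(3C_0)^q(Z+1)$. It also shows that, for every sufficiently small $h\ne0$, the interval $[\|h\|,2\|h\|]$ contains a good radius. The corresponding index $k$ tends to infinity as $h\to0$. By \eqref{good},
$$
\limsup_{h\to0}\frac{|f(x+h)-f(x)-\xi_\infty(h)|}{\|h\|}\le6C_0\eps.
$$
Hence $f$ is Fr\'echet differentiable at $x$ and $f'(x)=\xi_\infty$.

It remains to select a suitable outcome. By \eqref{near}, the endpoints of $S_k$ are within $O(t_k)$ of $x$, so $\Delta(S_k)\to f'(x)v_\infty$. Using $\|f'(x)\|\le1$ and \eqref{young},
$$
\limsup_k\Psi(S_k,c^k)\le f'(x)v_\infty-\Lambda\|v_\infty-e\|^p\le f'(x)e+\Lambda^{1-q}.
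$$
Choose $\Lambda$ so that $\Lambda^{1-q}\le\delta/2$ and $192/(\Lambda\delta^p)\le\delta/20$. Fatou's lemma, applied to $2-\Psi(S_k,c^k)$, and Lemma \ref{sums}(a) give $\E f'(x)e\ge f(b)-f(a)-\delta/2$. As $f'(x)e\le1$ and $f(b)-f(a)\ge-1$, it follows that
$$
\PP\big(f'(x)e\ge f(b)-f(a)-\delta\big)\ge\delta/6.
$$
On the other hand, each of the events $\rho_0>\delta$ and $Z>20\,\E Z/\delta$ has probability at most $\delta/20$. So some outcome satisfies (a) and avoids both events. Since $S_0\subset[a,b]$, \eqref{near} gives $\dist(x,[a,b])\le\delta$ for this outcome, and Lemma \ref{weak} gives (b).

Finally let $X=\R$, and assume $e=1$ by reflection. Repeat the construction allowing only $z=0$ in the definition of $G$. The lemmas of Section 2 hold with the same proofs. Now $v_k=1$, $\rho_k=0$, $x\in S_k$, and $\Psi(S_k,c^k)=\Delta(S_k)$ is a bounded submartingale, which converges almost surely. Since $1/7-1/8=1/56$, \eqref{central} gives
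$$
|f(x+h)-f(x)-\Delta(S_k')h|\le4\alpha_kt_k=4t\,\mathcal E(t),\qquad|h|\le\frac t{112},\quad t_{k+1}<t\le t_k.
$$
The middle three quarters of $S_k$ and of $S_k'$ share an interval of length at least $t_k/56$. Comparing the two affine approximations there, we get $|\Delta(S_k')-\Delta(S_k)|=O(\alpha_k)$, so $\Delta(S_k')$ converges as well. Call $r$ good if $t=112r\le t_0$ and $\mathcal E(t)\le2\eps$. The other radii in $(0,1)$ have measure at most $(Z+\ln112)/\eps$, and the proof ends as before.
\end{proof}

\section{The Integral Test}

Given a gauge $\phi$, a function $F$ on $\R^d$ and $0<a<b$, write
$$
\Phi_a^b(F)(x)=\int_a^b\phi(\omega(F)(x,t))\,\frac{dt}t.
$$
This quantity is stable under two kinds of perturbation. Indeed $|\omega(F+g)-\omega(F)|\le\omega(g)$, and
\begin{equation}\label{stable}
\omega(g)(x,t)\le\min\{2\|g\|_\infty/t,\ t\|D^2g\|_\infty\}.
\end{equation}
We will also use the following observation. If $F\le0$ and $F(x+h)=F(x-h)=0$ for some $|h|\le t$, then
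\begin{equation}\label{pair}
\omega(F)(x,t)\ge\frac1{4t}\sup_{B(x,t)}|F|.
\end{equation}
To see this, note that $2t\,\omega(F)(x,t)$ is at least $2|F(x)|$, and also at least $|F(y)|-2|F(x)|$ for each $y\in B(x,t)$.

Let $\kappa>0$. A \emph{$\kappa$-block} for $\phi$ is a nonzero, compactly supported, $1$-Lipschitz function $F\le0$ such that, for some $0<a<b$,
\begin{equation}\label{block}
\partial_1F+|\nabla F|^2\le\kappa\,\Phi_a^b(F)\quad\text{almost everywhere.}
\end{equation}
If a block is oriented along the gradient of another function and added to it, the gradient can grow only where much larger second differences are created. The next lemma iterates this operation, as is customary in convex integration.

\begin{lemma}\label{iterate}
Assume that there is a $\kappa$-block for $\phi$ in $\R^d$. Then there are $0<a<b$ and a smooth function $g$ on $\R^d$, with $g$ and $D^2g$ bounded and $|\nabla g|\le6$, such that $\Phi_a^b(g)\ge1/(8\kappa)$ everywhere.
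\end{lemma}

\begin{proof}
Replacing the block $F$ by $rF(\cdot/r)$, we may assume that it is supported in $B(0,1/2)$ and that $b\le1$ in \eqref{block}. Put $m=\max|F|$, $b'=12\sqrt d$ and $c_0=\phi(m/(8b'))\ln2$. Let $\tilde F$ be the convolution of $F$ with a smooth probability density of very small support. Then $\tilde F$ is supported in $B(0,1)$ and $\max|\tilde F|\ge m/2$. By Jensen's inequality, \eqref{stable} and the uniform continuity of $\Phi_a^b(F)$, we may also assume that
$$
\partial_1\tilde F+|\nabla\tilde F|^2\le\kappa\,\Phi_a^b(\tilde F)+\kappa c_0\quad\text{everywhere.}
$$
Given vectors $V_y$, $y\in10\mathbb Z^d$, choose orthogonal maps $O_y$ with $O_yV_y=|V_y|e_1$, and put $P(x)=\sum_y\tilde F(O_y(x-y))$. The support of $P$ occupies at most a fifth of each cube $x+[-5,5]^d$. So \eqref{pair} applies for $t\ge b'/2$, and gives $\Phi_a^{b'}(P)\ge c_0$ everywhere.

Let $Q(V)=\max\{|V|^2,4\}$. If $x\in B(y,1)$ and $|V_y|\le4$, then
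\begin{equation}\label{Q}
Q(V_y+\nabla P(x))-Q(V_y)\le16\kappa\,\Phi_a^{b'}(P)(x).
\end{equation}
Indeed, the left side vanishes if $|V_y|\le1$. Otherwise $|V_y+\nabla P(x)|^2-|V_y|^2$ is at most $2|V_y|$ times the value of $\partial_1\tilde F+|\nabla\tilde F|^2$ at $O_y(x-y)$, and this value is at most $2\kappa\Phi_a^{b'}(P)(x)$.

Fix $n\ge1/(4\kappa c_0)$ and put $g_0=0$. Given $g_k$, $k<n$, take a very small $r_k>0$, form $P=P_k$ with $V_y=\nabla g_k(r_ky)$, and define
$$
g_{k+1}(x)=g_k(x)+r_k\sum_{|V_y|\le4}\tilde F(O_y(x/r_k-y)).
$$
Since $D^2g_k$ is bounded, we can keep $|\nabla g_{k+1}|\le6$. We can also ensure that, whenever $|\nabla g_k(x)|\le3$, no omitted term has support meeting $B(x,r_kb')$. Let $g=g_n$ and $I_k(x)=\Phi_{r_ka}^{r_kb'}(g)(x)$. Choose the $r_k$ decreasing so fast that these ranges of scales are disjoint and that, whenever $|\nabla g_k(x)|\le3$,
\begin{gather*}
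I_k(x)\ge\tfrac12\Phi_a^{b'}(P_k)(x/r_k)\ge c_0/2,\\
Q(\nabla g_{k+1}(x))-Q(\nabla g_k(x))\le20\kappa\,\Phi_a^{b'}(P_k)(x/r_k)\le40\kappa I_k(x).
\end{gather*}
This is possible by \eqref{stable} and \eqref{Q}, because the errors are uniformly small and $\Phi_a^{b'}(P_k)\ge c_0$.

If $|\nabla g_k(x)|\le3$ for all $k<n$, then $\sum I_k(x)\ge nc_0/2\ge1/(8\kappa)$. Otherwise $Q(\nabla g_k(x))$ has increased from $4$ to more than $9$ at the first index where this fails, and $\sum I_k(x)\ge5/(40\kappa)$.
\end{proof}

\begin{lemma}\label{blocks}
There are $\kappa$-blocks for $\phi$ in $\R^d$, for every $\kappa>0$, in each of the following cases:

(a) $d=1$ and $\int_0^1\phi(s)s^{-2}\,ds=\infty$;

(b) $d=2$ and $\limsup_{s\to0}\phi(s)/s^2=\infty$;

(c) $d=4$ and $\int_0^1\phi(s)s^{-3}\,ds=\infty$.
\end{lemma}

\begin{proof}
(a) Let $F(s)=0$ for $s\le0$ and $F(s)=-s$ on $[0,1]$. Continue with $F'(s)=\min\{1,\frac\kappa4\phi(\frac1{8s})\}$ until $F$ reaches $0$. By hypothesis this happens at a finite point $L$, and we put $F=0$ afterwards. We only need to check \eqref{block} for $1<s<L$. The second differences at $s$ with increments $s$ and $s-1$ differ by $1+F(2s)-F(2s-1)\ge1$. So $\omega(F)(s,t)\ge1/(8s)$ for $s\le t\le2s$, and $F'+(F')^2\le2F'\le\kappa\Phi_1^{2L}(F)$.

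(b) Choose $0<\eps<1/2$ with $3\eps^2\le\kappa\phi(\eps/16)\ln2$, and let
$$
F(s,z)=-\eps\big(\eps(1-|s|)-|z|\big)^+.
$$
The left side of \eqref{block} is at most $3\eps^2$. Let $F(s,z)<0$ and $w=\eps(1-|s|)$. We can apply \eqref{pair} at $(s,z)$ with $h=(0,2w)$. It gives $\omega(F)\ge\eps/16$ for $2w\le t\le4w$, which proves \eqref{block} with $b=4$ when $2w\ge a$. When $2w<a$, it gives $\omega(F)\ge\eps^2/8$ for $a\le t\le1$, which is enough if $a$ is small.

(c) We use a well which recovers slowly inside a paraboloid, and place copies of it along a snowflake curve. The geometry of the curve ensures that each point where a well is recovering is close to the bottom of another one.

By a result of Assouad \cite[Proposition 4.4]{A}, $[0,1]$ with the metric $|\theta-\theta'|^{1/2}$ has a bi-Lipschitz embedding in $\R^3$. Hence there is an absolute constant $A_0\ge1$ such that, for any $M>0$, some $\gamma:[0,1]\to\R^3$ satisfies $\gamma(0)=0$ and
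$$
M|\theta-\theta'|^{1/2}\le|\gamma(\theta)-\gamma(\theta')|\le A_0M|\theta-\theta'|^{1/2}.
$$
The integer $M\ge8$ will be an absolute constant. Put $C_1=8A_0M$.

The hypothesis says that $\int_1^\infty\phi(c/\sqrt\sigma)\,d\sigma=\infty$ for every $c>0$. So there is a $C^1$ function $\chi\ge0$, supported in some interval $[2,L]$, with $|\chi'|\le1/2$, which increases on $[2,5]$ to $\chi(5)=1$ and satisfies
\begin{equation}\label{decay}
0\le-\chi'(\sigma)\le\frac\kappa4\,\phi\Big(\frac1{16C_1\sqrt\sigma}\Big),\qquad\sigma\ge5.
\end{equation}
Define a $C^1$ function on $\R\times\R^3$, vanishing for $\sigma\notin[2,L]$, by
$$
U(\sigma,\zeta)=-\chi(\sigma)\big((1-\nu)^+\big)^2,\qquad\nu=\frac{|\zeta|^2}{16\sigma}.
$$
Where $\nu<1$, we have $\partial_\sigma U=D-N$, with $D=-\chi'(1-\nu)^2$ and $N=2\chi\nu(1-\nu)/\sigma\in[0,1/4]$. Also $|\nabla_\zeta U|^2=\chi^2\nu(1-\nu)^2/\sigma\le N/2$. Therefore $|\nabla U|\le1$ and
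\begin{equation}\label{HJ}
\partial_\sigma U+|\nabla U|^2\le D+2D^2-N/2+2N^2\le2(-\chi'(\sigma))^+.
\end{equation}
Put $\eta=1/(2L)$. For a small $\tau_0>0$, let
$$
F=\min_{\tau_0\le\tau\le1}F_\tau,\qquad
F_\tau(s,z)=\eta\tau\,U\Big(\frac{s+\tau}{\eta\tau},\frac{z-\gamma(\eta\tau^2)}{\eta\tau}\Big).
$$
Then $F\le0$ is $1$-Lipschitz and compactly supported. At the point $x_\tau=(-\tau+5\eta\tau,\gamma(\eta\tau^2))$ we have $F(x_\tau)\le-\eta\tau$.

We first show that the support of $F$ is thin. Suppose $F_\tau(-u,z)<0$. Then $\sigma=(\tau-u)/(\eta\tau)\in(2,L)$, so $\tau/2<u<\tau$. Put $z_u=\gamma(\eta u^2)$ and $\ell=(\eta\tau^2-\eta u^2)^{1/2}$. We have
\begin{equation}\label{geom}
\eta\tau\sqrt\sigma\le\ell\le2\eta\tau\sqrt\sigma,\qquad
|z-\gamma(\eta\tau^2)|\le4\ell,\qquad
\frac{M\ell}2\le|z-z_u|\le2A_0M\ell.
\end{equation}
Let $E_u=\{z:F(-u,z)<0\}$, let $R>0$ and $\ell_0=2R/M$. By \eqref{geom}, $E_u\cap B(z_u,R)$ lies within $4\ell_0$ of the image under $\gamma$ of an interval of length at most $\ell_0^2$. Divide this interval into $M^2$ equal parts. We obtain a cover of $E_u\cap B(z_u,R)$ by $M^2$ balls of radius $(A_0+4)\ell_0$. Their total volume is $8(A_0+4)^3M^{-1}|B(z_u,R)|$. Fix $M>128(A_0+4)^3$. Taking $R=2t$, we see that $E_u$ occupies less than half of $B(z,t)$ whenever $t\ge|z-z_u|$. Consequently \eqref{pair} holds at $(-u,z)$ for all such $t$.

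Now let $x=(-u,z)$ be a point of differentiability of $F$. If $F(x)=0$, then $\nabla F(x)=0$. Otherwise $F(x)=F_\tau(x)<0$ for some $\tau$, and $\nabla F(x)=\nabla F_\tau(x)$ because $F\le F_\tau$. By \eqref{HJ}, the left side of \eqref{block} is at most $2(-\chi'(\sigma))^+\le1$. We may therefore assume $\sigma>5$. We verify \eqref{block} with $a=\eta\tau_0$ and $b=C_1$.

Suppose first that $u\ge\tau_0$. Then $\tau'=u/(1-5\eta)$ lies in $(u,\tau)\subset[\tau_0,1]$, and $x_{\tau'}$ has first coordinate $-u$. By \eqref{geom}, $|x-x_{\tau'}|\le3A_0M\ell\le t_x$, where $t_x=C_1\eta\tau\sqrt\sigma$. Since $F(x_{\tau'})\le-\eta\tau/2$, \eqref{pair} gives
$$
\omega(F)(x,t)\ge\frac1{16C_1\sqrt\sigma},\qquad t\in[t_x,2t_x]\subset[a,b].
$$
Together with \eqref{decay}, this proves \eqref{block} at $x$.

Suppose next that $u<\tau_0$. Then $\ell\le\tau<2\tau_0$, so $|x|$ and $|z-z_u|$ are at most $C_1\tau_0$. For $2C_1\tau_0\le t\le C_1$, put $\tau'=t/(2C_1)$. Since $|x_{\tau'}|\le C_1\tau'$, we have $x_{\tau'}\in B(x,t)$, and \eqref{pair} gives $\omega(F)(x,t)\ge\eta/(8C_1)$. Thus
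$$
\Phi_a^b(F)(x)\ge\phi\Big(\frac\eta{8C_1}\Big)\ln\frac1{2\tau_0}\ge\frac1\kappa
$$
if $\tau_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $q=1$ if $\dim H=1$, and $q=2$ otherwise. Let $L>\Lip(f)$. Theorem \ref{t1}, applied to $f/L$ and short segments, gives a dense set of points of Fr\'echet differentiability at which
$$
\int_0^1\phi(\beta(f)(x,t))\,\frac{dt}t\le C(x)\sum_{j\ge0}2^{jq}\phi(2^{-j}L).
$$
The series converges if $\int_0^1\phi(s)s^{-q-1}\,ds<\infty$. So (a) implies (b), which clearly implies (c).

For the remaining assertions, we show that (c) fails in each case of Lemma \ref{blocks}. The hypotheses of that lemma are preserved when $\phi$ is replaced by $\phi(2^{-j}\,\cdot)$. Hence Lemma \ref{iterate} provides smooth functions $g_j$, with $g_j$ and $D^2g_j$ bounded and $|\nabla g_j|\le6$, such that $\Phi_{a_j}^{b_j}(2^{-j}g_j)\ge2$ everywhere. Let
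$$
f(x)=\sum_{j\ge1}2^{-j}r_j\,g_j(x/r_j).
$$
If $r_j$ decreases fast enough, the series converges uniformly and the intervals $[r_ja_j,r_jb_j]$ are disjoint subsets of $(0,1)$. By \eqref{stable}, we may also arrange that each of them contributes at least $1$ to $\int_0^1\phi(\omega(f)(x,t))\,dt/t$, for every $x$. The series of gradients converges uniformly, so $\nabla f$ is bounded and uniformly continuous. Finally, composition with an orthogonal projection preserves $\omega$, and carries the example to any Hilbert space of larger dimension.
\end{proof}

\section{Smoothness of the Norm}

Let $X\ne\{0\}$ and $r$ be as in Theorem \ref{t3}, and denote the infimum in \eqref{strong} by $I(f)$. For $\lambda\ge0$, let $\mathcal K_\lambda$ be the set of $\xi\in X^*$ for which there is a $1$-Lipschitz function $f$ with $f-\xi$ bounded and $I(f)\ge\lambda$. These sets are symmetric and decrease with $\lambda$, and $\mathcal K_0$ is the unit ball $B_{X^*}$.

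\begin{lemma}\label{laminate}
If $\xi_0,\xi_1\in\mathcal K_\lambda$ and $0<\tau<1$, then $(1-\tau)\xi_0+\tau\xi_1\in\mathcal K_{\lambda+\eta}$, where
$\eta=\big(\tau(1-\tau)\|\xi_1-\xi_0\|/16\big)^r\ln2$.
\end{lemma}

\begin{proof}
Put $\xi=(1-\tau)\xi_0+\tau\xi_1$. We may write $\xi_1-\xi_0=Du$ with $D>0$ and $\|u\|=1$. Take $w\in X$ with $u(w)=1$ and $\|w\|\le2$. Let $f_i=\xi_i+b_i$ be functions as in the definition of $\mathcal K_\lambda$, and put $b_i^\rho=\rho b_i(\cdot/\rho)$ for a small $\rho>0$. Define
$$
f=\xi+\sup_{n\in\mathbb Z}\min\big\{(1-\tau)D(u-n/4)+b_1^\rho,\ -\tau D(u-n/4)+b_0^\rho\big\}.
$$
This is a supremum of minima of $1$-Lipschitz functions, so it is $1$-Lipschitz. It differs by $O(\rho)$ from $\xi+D\psi(u)$, where $\psi$ is a sawtooth function of period $1/4$, with slopes $1-\tau$ and $-\tau$ and oscillation $\tau(1-\tau)/4$. In particular $f-\xi$ is bounded.

There is a constant $M$, independent of small $\rho$, with the following property. If $u(x)$ is at distance at least $M\rho$ from the corners of $\psi$, then $f$ agrees on $B(x,\rho)$ with one of the functions $\rho f_i(\cdot/\rho)$, up to a constant. For such $x$, the scales $t<\rho$ contribute at least $\lambda$ to the integral in \eqref{strong}. Looking at two consecutive peaks and the valley between them on the line $x+\R w$, we find $\beta(f)(x,t)\ge D\tau(1-\tau)/16$ for $1/2\le t\le1$. These scales contribute at least $\eta$.

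For the remaining $x$, consider the second difference with increment $tw/4$ at the nearby corner on the same line. It gives $\beta(f)(x,t)\ge D/32$ for $\sqrt\rho\le t\le\tau(1-\tau)/4$. These scales alone contribute more than $\lambda+\eta$ when $\rho$ is small.
\end{proof}

We now average the norms defined by the sets $\mathcal K_\lambda$. Related renormings, based on slicing derivations, are due to Lancien \cite{L} and Raja \cite{R}.

\begin{proof}[Proof of Theorem \ref{t3}]
By Lemma \ref{laminate}, the sets $\mathcal K_\lambda$ are convex and $\lambda_*=\sup\{\lambda:0\in\mathcal K_\lambda\}$ is positive. By \eqref{strong}, it is finite. Functions of the form $\xi+\tau f_0$, with $f_0$ bounded and $1$-Lipschitz, show that
\begin{equation}\label{inner}
(1-\tau)B_{X^*}\subset\mathcal K_\lambda\quad\text{if }0<\tau<1\text{ and }\lambda<\tau^r\lambda_*.
\end{equation}
So for $\lambda<\lambda_*$ the Minkowski functional $N_\lambda$ of $\mathcal K_\lambda$ is an equivalent norm on $X^*$, increasing with $\lambda$. Applying Lemma \ref{laminate} to $\xi$ and $-\xi$, we find $\lambda_1\in(0,\lambda_*)$ with $\mathcal K_{\lambda_1}\subset\frac12B_{X^*}$. Define the equivalent norm
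$$
N=\int_0^{\lambda_1}N_\lambda\,d\lambda.
$$

Let $N(\xi)=N(\zeta)=1$ and $N(\xi-\zeta)=\eps>0$. Fix $\lambda\le\lambda_1$, and take numbers $s$ and $s'$ slightly larger than $N_\lambda(\xi)$ and $N_\lambda(\zeta)$. They are bounded above and below by positive constants independent of $\xi$, $\zeta$ and $\lambda$. The points $\xi/s$ and $\zeta/s'$ belong to $\mathcal K_\lambda$, and the triangle inequality gives $N(\xi/s-\zeta/s')\ge\eps/(2s)$. By Lemma \ref{laminate}, $(\xi+\zeta)/(s+s')\in\mathcal K_{\lambda+\eta}$ with $\eta=c\eps^r$. We take the constant $c>0$ so small that always $\eta<\min\{3^{-r}\lambda_*,\lambda_*-\lambda_1\}$. Thus
$$
N_{\lambda+\eta}(\xi+\zeta)\le N_\lambda(\xi)+N_\lambda(\zeta),\qquad0\le\lambda\le\lambda_1.
$$
We have $N_\lambda\ge2\|\cdot\|$ for $\lambda\ge\lambda_1$, and $N_\lambda\le\frac32\|\cdot\|$ for $\lambda\le\eta$ by \eqref{inner}. Integrating in $\lambda$, we obtain
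$$
2\ge\int_\eta^{\lambda_1+\eta}N_\lambda(\xi+\zeta)\,d\lambda
\ge N(\xi+\zeta)+\frac\eta2\|\xi+\zeta\|\ge(1+c'\eps^r)N(\xi+\zeta).
$$
Hence $N$ has modulus of convexity of power type $r$. In particular $X$ is reflexive. By the duality between uniform convexity and uniform smoothness \cite[Chapter 10]{Pi2}, the norm on $X$ dual to $N$ satisfies \eqref{smooth} with $p=r/(r-1)$.
\end{proof}

\section{Open Questions}

\noindent{\bf 1.} In dimensions $2$ and $3$, Theorem \ref{t2} identifies the exponent but not the exact class of gauges. Does every Lipschitz function on $\R^2$ have a point where the integral in \eqref{jones} converges?

\noindent{\bf 2.} Theorems \ref{t1} and \ref{t3} place $p$-smoothness between the strong and the weak estimate with exponent $q$. Which linear property of $X$ is equivalent to the weak estimate?

\noindent{\bf 3.} Any two Lipschitz functions on a Hilbert space have a common point of Fr\'echet differentiability \cite{LPT}. What is the best rate at such a point? Segments can increase only one slope at a time, so our argument does not apply to pairs.

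\end{document}
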